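\documentclass[11pt]{amsart}
\usepackage{hyperref,mathtools,amssymb,enumitem}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand\eps{\varepsilon}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\ud{\,\mathrm{d}}
\newcommand\ii{\mathrm{i}}
\newcommand\bb{\mathfrak{b}}
\newcommand\cA{\mathcal{A}}
\newcommand\cL{\mathcal{L}}
\newcommand\cO{\mathcal{O}}
\newcommand\cS{\mathcal{S}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Rigidity of small double breathers]
{Rigidity of small double breathers\\ for the nonlinear Klein-Gordon equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, up to scaling, the sine-Gordon equation is the only analytic nonlinear Klein-Gordon equation on the line with small double breathers. These are global, exponentially localized solutions whose envelope tends to a two-soliton bound state of the cubic Schr\"odinger equation. One sequence of such solutions is enough, and it need not be periodic in time. No parity, growth, genericity or closeness assumption is made on the nonlinearity.
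\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
This article concerns the equation
\begin{equation}\label{eq:kg}
\partial_t^2\phi=\partial_x^2\phi-f(\phi),\quad (t,x)\in\R\times\R,
\end{equation}
where
\begin{equation}\label{eq:f}
f\in\mathcal C^\infty(\R,\R),\quad f(0)=0,\quad f'(0)=1.
\end{equation}
Solutions are real-valued and global, with $(\phi,\partial_t\phi)$ continuous in $H^1\times L^2$.

For $f=\sin$, Hirota's formula \cite{HiSG} gives the solutions
\begin{equation}\label{eq:hirota}
\phi=-2\ii\log\frac{F_+}{F_-},\quad
F_\pm=\sum_{S\subset\{1,\dots,N\}}(\pm\ii)^{|S|}\prod_{j\in S}E_j
\prod_{\substack{i,j\in S\\ i<j}}\Bigl(\frac{a_i-a_j}{a_i+a_j}\Bigr)^2,
\end{equation}
where $E_j$ is any multiple of $\exp\bigl(\frac12(a_j+a_j^{-1})x+\frac12(a_j-a_j^{-1})t\bigr)$. One pair of conjugate parameters on the unit circle gives the classical breather. Two such pairs give a \emph{double breather}, a localized solution with two frequencies whose amplitude beats in time.

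It is an old question, see \cite{Br}, to what extent the sine is characterized by the existence of breathers. Rigidity theorems are known for small perturbations of the sine \cite{BMW,De1,De2}, for breathers of a prescribed form \cite{Ma}, and when the small amplitude expansion converges on a complex domain of prescribed size \cite{Ki}. Following the formal analysis of \cite{SK}, small single-bump breathers were excluded in \cite{GGSZ} for odd analytic nonlinearities with nonzero Stokes constant. That condition is generic, but it does not identify the exceptional nonlinearities. Sequences of small breathers with bounded periods were described in \cite{KM1,KM2}: under an amplitude-energy relation, their envelopes are sums of widely separated solitons.

Double breathers lie outside these results, since their beating period tends to infinity in the small amplitude limit. Numerically, they approximate the long-lived modulated oscillons of several nonintegrable models \cite{BRSW,LE}. Here we determine the equations for which such solutions exist exactly.

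The envelopes of small solutions are governed by
\begin{equation}\label{eq:nls}
\ii\partial_TA+\partial_y^2A+2|A|^2A=0.
\end{equation}
Given $0<\kappa_1<\kappa_2$ and reals $y_j,\theta_j$, set $\alpha_j=e^{\kappa_j(y-y_j)+\ii\kappa_j^2T+\ii\theta_j}$, $\beta_j=\bar\alpha_j$ and
\begin{equation}\label{eq:tau}
\tau_n=\sum_{|I|-|J|=n}\frac{V_I^2V_J^2}{\prod_{i\in I,\,j\in J}(\kappa_i+\kappa_j)^2}
\prod_{i\in I}\alpha_i\prod_{j\in J}\beta_j,\quad
V_I=\prod_{\substack{i,i'\in I\\ i<i'}}(\kappa_i-\kappa_{i'}),
\end{equation}
with $I,J\subset\{1,2\}$. The solution $A=\tau_1/\tau_0$ of \eqref{eq:nls} is called a \emph{two-soliton bound state}. The best known example has $A(0,y)=2\sech y$, see \cite{SY}.

\begin{theorem}\label{th:1}
Assume \eqref{eq:f}. Let $\{\phi_k\}_k$ be solutions of \eqref{eq:kg} and let $\eps_k\to0^+$. Suppose
\begin{enumerate}
\item[\textnormal{(H1)}] \emph{Localization.} There exist $C,c_0>0$ such that for all $k,t,x$,
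\[
|\phi_k(t,x)|+|\partial_t\phi_k(t,x)|\leq C\eps_ke^{-c_0\eps_k|x|}.
\]
\item[\textnormal{(H2)}] \emph{Two-soliton envelope.} There exist $\lambda>0$ and a two-soliton bound state $A$ such that for each $T\in\R$, in the sense of distributions in $y$,
\[
\eps_k^{-1}e^{2\ii T/\eps_k^2}\,(\phi_k+\ii\partial_t\phi_k)\Bigl(\frac{2T}{\eps_k^2},\frac y{\eps_k}\Bigr)\longrightarrow\lambda A(T,y).
\]
\end{enumerate}
Then $f$ has the same Taylor series at $0$ as $\frac\lambda4\sin\frac{4\phi}\lambda$. In particular, if $f$ is analytic near $0$, these functions coincide near $0$.

Conversely, for $f(\phi)=\frac\lambda4\sin\frac{4\phi}\lambda$, such a sequence exists for every $A$.
\end{theorem}

\begin{remark}
The theorem excludes small double breathers for every polynomial nonlinearity, including the cubic equation and the $\phi^4$ model near a vacuum. The solutions $\phi_k$ may be periodic with unbounded periods, quasi-periodic, or neither. The parameters of $A$ are arbitrary.
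\end{remark}

\begin{remark}
We do not treat bound states of three or more solitons. Nor do we decide whether small breathers with a \emph{one}-soliton envelope characterize the sine. In that case the obstruction is exponentially small in $\eps$, whereas ours appears at a finite order, which depends on $f$ and can be arbitrarily high.
\end{remark}

\subsection{Sketch of the proof}
First, we show that a localized solution is smooth at the scale $1/\eps$, uniformly in time. Formal normal forms can then be applied to it.

Second, we conjugate \eqref{eq:kg} to a flow of the Schr\"odinger hierarchy up to a first obstacle, in the sense of Kodama \cite{Ko,KoMi}. For this we use the boost and bilocal deformations introduced in \cite{BBL}. The obstacle is read off from tree-level scattering amplitudes. It is well known that the vanishing of all these amplitudes singles out the sine-Gordon, sinh-Gordon and Tzitz\'eica interactions \cite{Do,GMSVZ}. We need the finer fact that the first nonzero amplitude vanishes to order at most four at threshold. This confines the obstacle to an explicit space of dimension at most three.

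Third, we show that the obstacle satisfies a Fermi golden rule orthogonality condition on $A$. As in \cite{KM1}, such a condition comes from passing to the limit in an exact absence of radiation. Here radiation is measured by the scattering coefficient, as in the perturbation theory of \cite{Ka}.

Finally, we show that no nonzero obstacle satisfies this condition. We interpolate the orthogonality relations analytically and examine one pole and the high frequency asymptotics. High harmonics and arithmetic arguments were used for the single sine-Gordon breather in \cite{De1,De2}.

\subsection{Notation}
We write $f_n=f^{(n)}(0)$ and $\cS=\cS(\R,\C)$, and we often omit the index $k$.

A \emph{local functional} is the integral of a polynomial, without constant term, in $q=\psi$, $r=\bar\psi$ and their derivatives. The \emph{degree} of a monomial is its number of factors. Its \emph{weight} is its degree plus its number of derivatives. It is \emph{neutral} if it has as many factors $q$ as factors $r$. The flow of $G$ is $\ii q_t=\delta G/\delta r$, $\ii r_t=-\delta G/\delta q$, and $\{F,G\}$ is the derivative of $F$ along this flow. We set
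\[
\rho=qr,\quad \sigma_+=\rho+\partial_y^2\log q,\quad \sigma_-=\rho+\partial_y^2\log r.
\]
The expressions $\rho^2\sigma_\pm$ and $\rho^2\sigma_+\sigma_-$ are differential polynomials.

\section{Regularity bounds}

\begin{lemma}\label{le:reg}
Under \textnormal{(H1)}, the functions
\[
\psi_k(t,y)=\frac1{\sqrt2\,\eps_k}(\phi_k+\ii\partial_t\phi_k)(t,y/\eps_k)
\]
are bounded in $\cS$, uniformly in $t\in\R$ and $k$ large.
\end{lemma}

\begin{proof}
Let $u=\eps^{-1}\phi(t,y/\eps)$, $\Lambda=(1-\eps^2\partial_y^2)^{1/2}$ and $w=u+\ii\Lambda^{-1}\partial_tu$. Then
\[
\ii\partial_tw-\Lambda w=\eps\Lambda^{-1}G,\quad G=\tfrac12f_2u^2+\eps u^3n(\eps u),
\]
with $n$ smooth. Fix $\delta=c_0/2$ and set $\|w\|_\nu=\sup_t\sum_\pm\|e^{\pm\delta y}w(t)\|_{H^\nu}$. By (H1), $\|w\|_0\lesssim1$.

We first claim that, for any real $\nu$,
\begin{equation}\label{eq:lin}
\ii\partial_tv-\Lambda v=\eps^2\Lambda^{-1}F\quad\Longrightarrow\quad
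\|v\|_{\nu+9/10}\lesssim\|v\|_0+\|F\|_\nu.
\end{equation}
Indeed, the weight replaces the symbol of $\Lambda$ by $\Lambda(\xi\pm\ii\delta)$. For $|\xi|\approx2^j\geq1$, its imaginary part has size $\eps^22^j/|\Lambda|$. A bounded solution is thus given by the Duhamel integral from $t=-\infty$ or $t=+\infty$, according to the sign of $\xi$. This gains a factor $2^{-j}$ on each dyadic block, and \eqref{eq:lin} follows by summation.

Next, we remove the quadratic term as in \cite{Sh}. Let $\Theta_{\pm\pm}=\Lambda(\xi+\eta)\mp\Lambda(\xi)\mp\Lambda(\eta)$, where $|\im\xi|\leq\delta$ and $\eta\in\R$. Let $\Lambda_{\min}$ and $\Lambda_{\max}$ be the smallest and largest moduli of the three terms. The product of the four phases is $-3-4\eps^2(\xi^2+\xi\eta+\eta^2)$, of size $\Lambda_{\max}^2$. If one phase has modulus at most $1$, changing the sign of its smallest term gives, up to sign, another phase which is $O(\Lambda_{\min})$. Hence
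\begin{equation}\label{eq:phase}
|\Theta_{\pm\pm}|^{-1}\lesssim\Lambda_{\min}.
\end{equation}
Let $B_{\pm\pm}$ be the bilinear multiplier with symbol $f_2/(8\Theta_{\pm\pm})$, and set
\[
\tilde w=w+\eps\Lambda^{-1}\sum B_{\pm\pm}(w^\pm,w^\pm),\quad w^+=w,\quad w^-=\bar w.
\]
Then $\tilde w$ solves the equation in \eqref{eq:lin}, where $F$ is the sum of $u^3n(\eps u)$ and of terms of the form $B_{\pm\pm}(\Lambda^{-1}G,w^\pm)$. By \eqref{eq:phase}, all these bilinear operators have bounded symbols once the factor $\Lambda^{-1}$ is included. So they obey the Sobolev product laws.

Assume $\|w\|_\nu\lesssim1$ for some $\nu\geq0$. By (H1) and the Moser estimates, $\|u^2\|_\nu+\|u^3n(\eps u)\|_\nu\lesssim1$. Thus \eqref{eq:lin} gives $\eps\|w\|_{\nu+9/10}\lesssim1$, and so
\[
\|\tilde w-w\|_{\nu+3/10}\lesssim\eps\|w\|_{\nu+9/10}\|w\|_0\lesssim1.
\]
Moreover $\|F\|_{\nu-3/5}\lesssim1$, so that $\|\tilde w\|_{\nu+3/10}\lesssim1$ by \eqref{eq:lin}. Therefore $\|w\|_{\nu+3/10}\lesssim1$, and we conclude by induction.
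\end{proof}

\section{Proof of Theorem \ref{th:1}}

\subsection{The sine-Gordon equation}
We begin with the converse statement. By scaling, we take $\lambda=4$. In \eqref{eq:hirota}, let $N=4$ and, for $j=1,2$,
\[
\omega_j=(1-\eps^2\kappa_j^2)^{1/2},\quad a_j=\bar a_{j+2}=\eps\kappa_j-\ii\omega_j,\quad
E_j=\bar E_{j+2}=\tfrac\eps2e^{\kappa_j(\eps x-y_j)-\ii\omega_jt+\ii\theta_j}.
\]
The factor $(a_i-a_j)^2/(a_i+a_j)^2$ is equivalent to $-\frac14\eps^2(\kappa_1-\kappa_2)^2$ for the pairs $(1,2)$ and $(3,4)$. It is equivalent to $-4\eps^{-2}(\kappa_i+\kappa_j)^{-2}$ for the pairs $(i,j+2)$. Thus, as polynomials in the $2E_j/\eps$, the functions $\re F_+$ and $\frac2\eps\im F_+$ converge to $\tau_0$ and $\tau_1+\tau_{-1}$. By \eqref{eq:p} below, $\tau_0$ is comparable to the sum of the moduli of its terms. Hence $\phi=4\arctan(\im F_+/\re F_+)$ satisfies (H1) with $c_0=\kappa_1$, and (H2).

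\subsection{Equation of the envelope}
From now on, we assume (H1) and (H2). The function $\psi$ of Lemma~\ref{le:reg} follows the flow of a Hamiltonian whose Taylor series is
\[
H=\int|\psi|^2+\frac{\eps^2}2(\partial_yu)^2+\sum_{n\geq2}\frac{\eps^{n-1}f_n}{(n+1)!}u^{n+1},
\quad u=\frac{\psi+\bar\psi}{\sqrt2}.
\]
The terms of weight $w$ carry the factor $\eps^{w-2}$.

A \emph{formal change of variables} is a series $\mathrm{id}+\sum_{n\geq1}\eps^n\Phi_n$, where the $\Phi_n$ are continuous real-polynomial maps of $\cS$. These series form a group acting on formal vector fields. Let $B_\mu=O(\eps)$ be a series of real functionals, polynomial in $\mu$ at each order, whose vector fields are such maps. Its flow, computed order by order, is a formal change of variables. This flow conjugates the vector fields of $F_0$ and $F_\mu$ whenever $\partial_\mu F_\mu=\{F_\mu,B_\mu\}$. We call it local if $B_\mu$ is local. By Lemma~\ref{le:reg}, the truncation at order $\eps^n$ of any formal conjugation applies to $\psi_k$, with an error in the equation which is $O(\eps^{n+1})$ in $\cS$, uniformly in time.

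The bracket with $\int|\psi|^2$ acts diagonally on monomials, and its kernel consists of the neutral ones. So a local change of variables makes $H$ neutral to all orders. This is the usual Birkhoff normal form, see \emph{e.g.} \cite{Pa}. It begins with
\[
\int|\psi|^2+\frac{\eps^2}2\int\bigl(|\partial_y\psi|^2-\gamma|\psi|^4\bigr),\quad\gamma=\frac{5f_2^2-3f_3}{24},
\]
where $\gamma$ is given by the frequency shift of the oscillator $\ddot u+f(u)=0$. Passing to the limit in the equation and using (H2), we find that $A$ solves \eqref{eq:nls} with $\gamma\lambda^2$ in place of $2$. Therefore $\gamma\lambda^2=2$. Rescaling $\phi$ and $f$, we assume
\[
\gamma=1,\quad\lambda=\sqrt2.
\]
\emph{For the sake of contradiction, we suppose that $f$ and $\sin(\sqrt8\,\phi)/\sqrt8$ have different Taylor series.}

We recall some facts on \eqref{eq:nls}, see \cite[Part I]{FT}. For $\psi\in\cS$ and $\zeta\in\R$, let $\Psi$ solve
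\[
\Psi_1'=\tfrac{\ii\zeta}2\Psi_1+q\Psi_2,\quad
\Psi_2'=-r\Psi_1-\tfrac{\ii\zeta}2\Psi_2,\quad
\Psi\sim(e^{\ii\zeta y/2},0)\ \text{ at }-\infty,
\]
and set $\bb(\zeta)=\lim_{y\to+\infty}e^{\ii\zeta y/2}\Psi_2$.
\begin{enumerate}
\item[(Z1)] There are commuting real neutral local functionals $Q_j$, $j\geq2$, of weight $j$ and with quadratic part $\int r(-\ii\partial_y)^{j-2}q$, such that $\{\bb,Q_j\}=\ii\zeta^{j-2}\bb$. In particular, $Q_2=\int\rho$ and $Q_4=\int q_yr_y-\rho^2$.
\item[(Z2)] The functional $\bb$, its differential and their derivatives in $\zeta$ are continuous. They are bounded for $\psi$ in bounded sets of $\cS$ and $\zeta$ in compact sets.
\item[(Z3)] At $\psi=A(T)$, the vector field of $\bb$ is $C(\zeta)(\Psi_1^2,-\Psi_2^2)$, where $C$ is smooth, has modulus one and does not depend on $T$.
\end{enumerate}

\subsection{Removable terms}
An \emph{integrable family} is a sequence of series $\tilde Q_j=Q_j+O(\eps)$ with the following properties. The coefficient of $\eps^n$ in $\tilde Q_j$ is a real neutral local functional of weight $j+n$, one has $\tilde Q_2=Q_2$, and a single formal change of variables conjugates the vector fields of all the $\tilde Q_j$ to those of the $Q_j$. An \emph{integrable Hamiltonian} is a series
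\[
I=Q_2+\tfrac12\eps^2\tilde Q_4+\sum_{j\geq5}c_j\eps^{j-2}\tilde Q_j,\quad c_j\in\R.
\]
Let $h_j$ be a real neutral density of $\tilde Q_j$, chosen by a fixed linear rule. We consider the generators
\begin{equation}\label{eq:gen}
B=\int y\,h_j\quad\text{and}\quad B=\int h_i(y)\int_{-\infty}^yh_j,
\end{equation}
to which we assign the weights $j-1$ and $i+j-1$. Their vector fields map $\cS$ to $\cS$.

\begin{lemma}\label{le:def}
Let $I$ be integrable, let $B$ be a generator \eqref{eq:gen} of weight $w-2\geq3$, and let $\mu\in\R$. There is an integrable Hamiltonian equal to $I+\frac\mu2\eps^{w-2}\{Q_4,B\}+O(\eps^{w-1})$.
\end{lemma}

\begin{proof}
Following \cite{BBL}, we solve $\partial_\mu\tilde Q_l=\eps^{w-4}\{\tilde Q_l,B_\mu\}$, where $B_\mu$ is built from the densities at time $\mu$. Suppose that the $\tilde Q_l$ are local and commute modulo $\eps^n$. To that order, there are local currents with $\{h_j,\tilde Q_l\}=-\partial_yF_{jl}$. Then $\{B,\tilde Q_l\}$ equals
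\begin{equation}\label{eq:cur}
\int F_{jl}\quad\text{or}\quad\int F_{il}h_j-h_iF_{jl},
\end{equation}
respectively. These functionals are local and neutral, and they vanish for $l=2$. So the $\tilde Q_l$ are local modulo $\eps^{n+1}$, and they commute to that order by the Jacobi identity. By induction we obtain a family of local series, conjugate to the initial one by the flow of $\eps^{w-4}B_\mu$.
\end{proof}

We say that $H$ is \emph{reduced at weight $w$ with remainder $R$} if a local change of variables turns it into a neutral series
\begin{equation}\label{eq:red}
I+\eps^{w-2}R+O(\eps^{w-1}),
\end{equation}
with $I$ integrable and $R$ of weight $w$. This holds for $w=5$. We may add to $R$ a multiple of $Q_w$, by changing $c_w$. We may add the leading term of $\mu\{Q_4,B\}$, by Lemma~\ref{le:def}. We may also add $\{Q_4,\chi\}$ for any real neutral local $\chi$ of weight $w-2$, by a local change of variables. We call the combinations of these terms \emph{removable}.

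For $d\geq2$, let $\iota_j=1$ for $j\leq d$ and $\iota_j=-1$ for $d<j\leq2d$. A neutral functional of degree $2d$ is determined by its Fourier symbol. This is a polynomial on $\{\sum\iota_j\xi_j=0\}$, symmetric in each group of $d$ variables. Set
\[
\Gamma_d=\Bigl\{\xi\in\R^{2d}:\ \sum\iota_j\xi_j=\sum\iota_j\xi_j^2=0\Bigr\}.
\]

\begin{lemma}\label{le:rem}
The terms of degrees $2$ and $4$ in $R$ can be removed, at the cost of changing the higher degrees. The same holds for the lowest degree term of $R$ if its symbol vanishes on $\Gamma_d$.
\end{lemma}

\begin{proof}
On the lowest degree term, $\chi\mapsto\{Q_4,\chi\}$ multiplies the symbol by $\pm\ii\sum\iota_j\xi_j^2$. This quadratic form is indefinite on $\{\sum\iota_j\xi_j=0\}$, so it divides every polynomial vanishing on $\Gamma_d$. The second assertion follows.

The quadratic term is removed with $Q_w$. The set $\Gamma_2$ is given by $\{\xi_1,\xi_2\}=\{\xi_3,\xi_4\}$. So it remains to cancel a real symmetric polynomial $e(\xi_1,\xi_2)$, homogeneous of degree $w-4$. For $l=4$, the second functional in \eqref{eq:cur} contributes a nonzero multiple of
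\[
(\xi_1-\xi_2)(\xi_1^{i-2}\xi_2^{j-2}-\xi_1^{j-2}\xi_2^{i-2}).
\]
These polynomials span the symmetric polynomials vanishing on the diagonal.

To adjust the diagonal, we evaluate densities on plane waves $\sqrt\rho\,e^{\ii vy}$. The density $h$ of $Q_{n+2}$ becomes $\rho v^n+\ell_n\rho^2v^{n-2}+O(\rho^3)$. Up to higher derivatives, the flow of $Q_4$ reads $\rho_t+2(\rho v)_y=0$, $v_t+(v^2-2\rho)_y=0$. Hence the current $F$ of $h$ satisfies
\[
\partial_\rho F=2v\partial_\rho h-2\partial_vh,\quad\partial_vF=2\rho\partial_\rho h+2v\partial_vh.
\]
This gives $\ell_n=-\frac12n(n-1)$ and $F=2\rho v^{n+1}-n^2\rho^2v^{n-1}+O(\rho^3)$. For $n=w-3$, the removable term $\int F-2Q_w$ therefore has density $n\rho^2v^{n-1}+O(\rho^3)$ on plane waves. It has no quadratic part, and its quartic symbol is nonzero on the diagonal.
\end{proof}

\subsection{Scattering amplitudes}
Let $d\geq3$. We call $\xi\in\Gamma_d$ \emph{regular} if $\sum\iota_j\xi_j^3\neq0$ and
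\[
\Bigl(\sum_S\iota_j\xi_j\Bigr)^2\neq\sum_S\iota_j\xi_j^2
\quad\text{whenever}\quad\sum_S\iota_j=1,\quad3\leq|S|\leq2d-3.
\]
Regular points are dense in $\Gamma_d$. A \emph{resonant curve} through a regular point $\xi$ is an analytic curve
\[
p_j=\iota_j(\cosh\vartheta_j,\sinh\vartheta_j),\quad\vartheta_j=\eps\xi_j+O(\eps^2),\quad\sum p_j=0.
\]
Such curves exist by the implicit function theorem. Write $p_S=\sum_Sp_j$ and $G_S=(p_S^2-1)^{-1}$, where $(\omega,\xi)^2=\omega^2-\xi^2$. We define the amplitude
\[
\cA_d=\sum_{\text{trees}}\ \prod_{\text{vertices}}f_{\text{valence}-1}\prod_{\text{inner edges}}G_S.
\]
The trees have leaves $1,\dots,2d$ and inner vertices of valence at least $3$, and $S$ is the set of leaves on one side of the edge.

The amplitude has the following meaning. Take $2d-1$ plane waves with momenta $p_1,\dots,p_{2d-1}$ and commuting amplitudes $\eta_j$ such that $\eta_j^2=0$. Starting from their sum, solve \eqref{eq:kg} recursively in the $\eta_j$. Every coefficient is uniquely determined except that of $\eta_1\cdots\eta_{2d-1}$, which is resonant. The obstruction to solving for it is $\cA_d$.

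\begin{lemma}\label{le:amp}
If $f_2=0$, there is $d_0\geq3$ such that $\cA_d=0$ for $3\leq d<d_0$, while $\cA_{d_0}$ is not $O(\eps^3)$ on some resonant curve. If $f_2\neq0$, then $\cA_3$ is not $O(\eps^5)$ on some resonant curve.
\end{lemma}

\begin{proof}
\emph{Case $f_2=0$.} Let $g_n$ be the derivatives at $0$ of $\sin(\sqrt8\,\phi)/\sqrt8$, so that $f_3=g_3$. The amplitudes of the sine vanish. Indeed, \eqref{eq:hirota} solves the recursion above, and its denominators $a_i+a_j$ are nonzero on resonant curves.

Let $\ell$ be the least even integer with $f_\ell\neq0$, and let $n$ be the least integer with $f_{2n-1}\neq g_{2n-1}$. One of them is finite. Set $d_0=\min(\ell,n)$. In a tree with $2d$ leaves, the numbers $\text{valence}-2$ add up to $2d-2$, so the number of vertices of odd valence is even. Thus $\cA_d=0$ for $d<d_0$. If $n<\ell$, then $\cA_n=f_{2n-1}-g_{2n-1}\neq0$. If $\ell\leq n$, then
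\[
\cA_\ell=f_{2\ell-1}-g_{2\ell-1}+\tfrac12f_\ell^2\sum_{|S|=\ell}G_S.
\]
Choose $\xi$ such that both groups have mean zero, and set $\Sigma=\sum_{j\leq\ell}\xi_j^2>0$. With $N=\sum_S\iota_j$, which is even,
\[
p_S^2=N^2+\eps^2\Bigl[N\sum_S\iota_j\xi_j^2-\Bigl(\sum_S\iota_j\xi_j\Bigr)^2\Bigr]+O(\eps^3).
\]
For fixed $N$, the average of the bracket over $S$ is $\frac{N^2}\ell\Sigma-\frac{\ell^2-N^2}{2\ell(\ell-1)}\Sigma$. So the coefficient of $\eps^2$ in $\cA_\ell$ is a nonzero multiple of
\[
\sum_{j=0}^\ell\binom\ell j^2\frac{(2\ell-1)N^2-\ell^2}{(N^2-1)^2},\quad N=2j-\ell.
\]
Without the denominators, this sum is zero, by the formula for the variance of the hypergeometric law. The numerator increases with $|N|$, whereas $(N^2-1)^{-2}$ decreases strictly along $|N|=0,2,4,\dots$. Hence the sum is negative.

\emph{Case $f_2\neq0$.} We use the curve
\[
p_1=p_2=(\sqrt{1+\eps^2},\eps),\quad p_4=p_5=(-\sqrt{1+\eps^2},\eps),\quad
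p_{3},p_6=(\pm\sqrt{1+4\eps^2},-2\eps),
\]
which passes through the regular point $(1,1,-2,-1,-1,2)$. Set
\[
D=-\frac1{1+4\eps^2},\quad E=-\frac1{1+16\eps^2},\quad\Pi=\sqrt{(1+\eps^2)(1+4\eps^2)},
\]
and $D_\pm=(1+4\eps^2\pm2\Pi)^{-1}$. Up to complements and the exchanges $1\leftrightarrow2$, $4\leftrightarrow5$, the factors $G_S$ are
\begin{gather*}
G_{12}=G_{45}=\tfrac13,\quad G_{13}=G_{46}=D_+,\quad G_{16}=G_{34}=D_-,\quad G_{14}=D,\quad G_{36}=E,\\
G_{123},G_{126}=\frac1{4+8\eps^2\pm4\Pi},\quad G_{124}=G_{136}=-\frac1{8\eps^2},\quad G_{134}=\frac1{4\eps^2}.
\end{gather*}
Listing the trees, we have $\cA_3=f_5+f_2f_4X+f_3^2Y+f_2^2f_3Z+f_2^4W$, where
\begin{align*}
X&=\sum G_P,& Z&=\sum G_S(K_S+K_{S^c})+\sum G_PG_{P'},\\
Y&=\sum G_S,& W&=\sum G_SK_SK_{S^c}+\sum G_PG_{P'}G_{P''}.
\end{align*}
Here $P,P',P''$ are disjoint pairs, taken without order, $\{S,S^c\}$ runs over the ten splittings into two triples, and $K_S=\sum_{P\subset S}G_P$. We use the relations
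\[
D_++D_-=-\tfrac23,\quad D_+D_-=\tfrac13D,\quad DE=\tfrac13(D-4E).
\]
They give $X=-2+4D+E$ and $Y=-1$. Keeping the two sums apart in $Z$ and in $W$, they also give
\begin{align*}
Z&=(2-4D+8E)+\bigl(1-\tfrac{16}3D-\tfrac{14}3E+2D^2\bigr),\\
W&=\bigl(-1+\tfrac{20}3D-\tfrac{56}3E-4D^2\bigr)+\bigl(\tfrac43D+\tfrac{11}3E-2D^2\bigr)=-2-5X-3Z.
\end{align*}
Therefore
\[
\cA_3=\text{const}+f_2(f_4-5f_2^3)(32\eps^2-320\eps^4)-608f_2^2(f_3-3f_2^2)\eps^4+O(\eps^6).
\]
Since $\gamma>0$, we have $f_3<3f_2^2$. So the coefficients of $\eps^2$ and $\eps^4$ cannot both vanish.
\end{proof}

Let $R$ have no terms of degree less than $6$. We denote by $\cL_d[R](\xi)$ the derivative at $\mu=0$ of the analogous obstruction for the Hamiltonian $\frac12Q_4+\mu R$. It is a sum over trees with one vertex from $R$ and all other vertices from $\int\rho^2$. If $R$ has no terms of degree less than $2d$, then $\cL_d[R]$ is a fixed nonzero multiple of its symbol of degree $2d$.

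\begin{lemma}\label{le:link}
If $H$ is reduced at weight $w$ with such a remainder $R$, then on any resonant curve,
\[
\cA_d=\eps^{w-2d}\bigl(C_d\,\cL_d[R](\xi)+O(\eps)\bigr),
\]
where $C_d\neq0$ is a constant. Moreover, $\cL_d[R]$ is invariant under $\xi\mapsto-\xi$ and $\xi\mapsto\xi+(v,\dots,v)$.
\end{lemma}

\begin{proof}
In the rescaled variables, the obstruction for $H$ is a constant multiple of $\eps^{2d-2}\cA_d$. A local change of variables maps solutions modulo $\eta_1\cdots\eta_{2d-1}$ to such solutions. It acts on the initial waves and on the residual by its linear part, which is $\mathrm{id}+O(\eps)$. So the obstruction is unchanged up to a factor $1+O(\eps)$, and we may compute it for \eqref{eq:red}.

Remove $Q_2$ by a phase rotation and divide by $\eps^2$. Since $\xi$ is regular, all the denominators of the recursion are now invertible power series in $\eps$. Hence the obstruction for \eqref{eq:red} is $\mathcal E+\eps^{w-2}\cL_d[R]+O(\eps^{w-1})$. Here $\mathcal E$ is the coefficient of $\eta_1\cdots\eta_{2d-1}$ in the residual for $I$, computed with the linear frequencies of $I$. For these frequencies, the mismatch of the last monomial is $\delta=O(\eps^{w-1})$.

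Let $U$ be this approximate solution for $I$. Let $\mathcal Z,\mathcal Z'$ be the vector fields of $I,\tilde Q_5$, and let $\mathcal D,\mathcal D'$ be the corresponding time derivatives on products of plane waves. Since the fields commute,
\[
(\mathcal D-\mathrm d\mathcal Z(U))(\mathcal D'U-\mathcal Z'(U))=(\mathcal D'-\mathrm d\mathcal Z'(U))(\mathcal DU-\mathcal Z(U)).
\]
By induction on the number of factors $\eta_j$, the residual $\mathcal D'U-\mathcal Z'(U)$ contains only the last monomial. Its coefficient $\mathcal E'$ is $O(1)$ and satisfies $\delta\mathcal E'=\delta'\mathcal E$, where $\delta'=\pm\sum\iota_j\xi_j^3+O(\eps)$. Thus $\mathcal E=O(\eps^{w-1})$, which proves the formula.

The last assertion holds because $\cA_d$ is invariant under $\vartheta_j\mapsto-\vartheta_j$ and $\vartheta_j\mapsto\vartheta_j+\eps v$.
\end{proof}

\subsection{The first obstacle}

\begin{proposition}\label{pr:nf}
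There exist $m\geq3$ and $(a,b,c)\in\R^3\setminus\{0\}$, with $b=0$ if $m=3$ and $c=0$ if $m\neq5$, such that $H$ is reduced at weight $2m$ with remainder
\begin{equation}\label{eq:O}
\cO=\int o,\quad o=a\rho^m+\tfrac b2\rho^{m-1}(\sigma_++\sigma_-)+c\rho^3\sigma_+\sigma_-.
\end{equation}
\end{proposition}

\begin{proof}
We apply Lemma~\ref{le:rem} for $w=5,6,\dots$. At each weight, either $R$ is entirely removed, or we reach a lowest degree $2d\geq6$ whose symbol is nonzero on $\Gamma_d$. By Lemmas~\ref{le:amp} and \ref{le:link}, the second case must occur. If $f_2=0$, it occurs with $w\leq2d_0+2$ and $d\geq d_0$. If $f_2\neq0$, it occurs with $w\leq10$. The symbol is homogeneous of degree $w-2d$, and it is even on $\Gamma_d$. So $w=2m$, and either $d\in\{m-1,m\}$ or $(d,m)=(3,5)$.

The symbol is also translation invariant on $\Gamma_d$, so it is a polynomial in the central moments of the two groups of variables. On $\Gamma_d$, these groups have the same second moment $\Sigma$. For three variables, the fourth central moment is proportional to $\Sigma^2$. Hence the symbol is a real multiple of $\Sigma^{m-d}$ on $\Gamma_d$.

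The lowest degree symbols of the three terms in \eqref{eq:O} are nonzero multiples of $1$, $\Sigma$ and $\Sigma^2$ on the respective sets $\Gamma_d$. We set aside the appropriate term and use Lemma~\ref{le:rem} to remove what remains in degree $2d$. The terms in \eqref{eq:O} are invariant under $\psi\mapsto e^{\ii vy}\psi$, so their contributions to all the $\cL_{d'}$ are translation invariant. By Lemma~\ref{le:link}, the remaining symbol of degree $2d+2$ is then translation invariant on $\Gamma_{d+1}$. We repeat the argument up to degree $2m$.
\end{proof}

We now conjugate the $\tilde Q_j$ to the $Q_j$, truncate, remove the phase $e^{-\ii t}$ and set $T=\frac12\eps^2t$. We obtain functions $v_k(T)$, bounded in $\cS$ uniformly in $T$ and $k$, such that
\begin{equation}\label{eq:v}
\ii\partial_Tv_k=\frac\delta{\delta r}\Bigl(Q_4+2\sum_{j=5}^{2m}c_j\eps_k^{j-4}Q_j+2\eps_k^{2m-4}\cO\Bigr)(v_k)+O(\eps_k^{2m-3}).
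\end{equation}
By (H2) and compactness, $v_k(T)\to A(T)$ in $\cS$ for each $T$.

\subsection{The Fermi golden rule}
By a translation in $T$ and a phase rotation, we assume $\theta_1=\theta_2=0$. Let $s=-\ii T$. Then \eqref{eq:nls} becomes
\begin{equation}\label{eq:akns}
q_s+q_{yy}+2q^2r=0,\quad r_s=r_{yy}+2qr^2.
\end{equation}
In \eqref{eq:tau}, we now allow $I\subset\{1,2,3\}$, with $\kappa_3=z\in\C$ and $\alpha_3=\eta e^{zy-z^2s}$. For every $n$, the pair $(\tau_{n+1}/\tau_n,\tau_{n-1}/\tau_n)$ solves \eqref{eq:akns}, and
\begin{equation}\label{eq:toda}
\partial_y^2\log\tau_n=\tau_{n+1}\tau_{n-1}/\tau_n^2,
\end{equation}
see \cite{HiNLS} and \cite[Chapter 5]{Ne}. We take $(q,r)=(\tau_1/\tau_0,\tau_{-1}/\tau_0)$, so that $\rho=\partial_y^2\log\tau_0$ and $\sigma_\pm=\partial_y^2\log\tau_{\pm1}$. A dot denotes $\partial_\eta$ at $\eta=0$. Set $\Delta=\kappa_2^2-\kappa_1^2$ and $\zeta_n=(n\Delta-\kappa_2^2)^{1/2}$. For $z=\ii\zeta_n$, the function $\dot o$ is $2\pi/\Delta$-periodic in $T$.

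\begin{lemma}\label{le:fgr}
For every integer $n>\kappa_2^2/\Delta$ and $z=\ii\zeta_n$,
\begin{equation}\label{eq:fgr}
\int_0^{2\pi/\Delta}\!\!\int_\R\dot o\ud y\ud T=0.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:v} and (Z1), the coefficient $\bb_k(\zeta,T)$ of $v_k(T)$ satisfies
\[
\partial_T\bb_k-\ii\Omega_k\bb_k=2\eps_k^{2m-4}\bigl(\{\bb,\cO\}(v_k)+O(\eps_k)\bigr),
\]
where $\Omega_k=\zeta^2+O(\eps_k)$ is a real polynomial. Multiply by $g(\zeta)e^{-\ii\Omega_kT}$, with $g\in\mathcal C_c^\infty(0,\infty)$, and integrate in $\zeta$. By (Z2) and two integrations by parts, every term gains a factor $(1+T^2)^{-1}$, uniformly in $k$. In particular, the integral of the left side over $T\in\R$ is zero. We divide by $\eps_k^{2m-4}$ and use dominated convergence to get
\begin{equation}\label{eq:fgr0}
\int_\R\int g(\zeta)e^{-\ii\zeta^2T}\{\bb,\cO\}(A(T))\ud\zeta\ud T=0.
\end{equation}

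The quantity $e^{-\ii\zeta^2T}\bb$ is conserved by \eqref{eq:nls}. So by (Z3), $e^{-\ii\zeta^2T}(\Psi_1^2,-\Psi_2^2)$ solves the linearization of \eqref{eq:akns}. We claim that it equals $(\dot q,\dot r)$ for $z=\ii\zeta$. Near $y=-\infty$, both pairs are $e^{zy-z^2s}$ times convergent power series in $\alpha_1,\alpha_2,\beta_1,\beta_2$, with constant term $(1,0)$. The linearized equation determines the other coefficients recursively, because the divisor of a monomial of size $e^{\nu y}$ has imaginary part $\pm2\zeta\nu\neq0$. This proves the claim.

The integrand in \eqref{eq:fgr0} is therefore $-gC\int\dot o\ud y$. Write
\[
\int\dot o\ud y=\sum_nS_n(\zeta)e^{\ii(n\Delta-\kappa_2^2-\zeta^2)T},
\]
where the $S_n$ are smooth and decay rapidly in $n$. Fourier inversion turns \eqref{eq:fgr0} into $\sum_n\zeta_n^{-1}(gCS_n)(\zeta_n)=0$. Since $g$ is arbitrary, $S_n(\zeta_n)=0$.
\end{proof}

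\subsection{Nonvanishing of the radiation}
The next result contradicts Proposition~\ref{pr:nf}, and thus completes the proof of Theorem~\ref{th:1}.

\begin{proposition}\label{pr:nv}
Let $o$ have the form \eqref{eq:O}, where $m\geq3$, $b=0$ if $m=3$, and $c=0$ if $m\neq5$. If \eqref{eq:fgr} holds for all large $n$, then $a=b=c=0$.
\end{proposition}

\begin{proof}
By \eqref{eq:akns},
\[
\partial_s\rho^j=\partial_y\bigl(\rho^{j-1}(qr_y-rq_y)\bigr)+(j-1)\rho^j(\sigma_--\sigma_+).
\]
So in \eqref{eq:fgr} we may replace $\frac12(\sigma_++\sigma_-)$ by either $\sigma_+$ or $\sigma_-$. Step 1 applies to both choices.

\smallskip
\emph{Step 1. Interpolation.} At $\eta=0$,
\begin{equation}\label{eq:p}
\tau_0=\frac{e^{\kappa_1(y-y_1)+\kappa_2(y-y_2)}}{(\kappa_1+\kappa_2)^2}\bigl(2\cosh\Delta s+p(y)\bigr),
\quad p\geq\frac{(\kappa_1+\kappa_2)^2}{2\kappa_1\kappa_2}>2,
\end{equation}
where $p$ is a combination of the four functions $e^{(\pm\kappa_1\pm\kappa_2)y}$ with positive coefficients. Write $p=2\cosh\vartheta$, so that $\vartheta(y)\gtrsim1+|y|$. Modulo the period, $\tau_0$ has one zero in $\re s<0$, namely $s(y)=(\ii\pi-\vartheta(y))/\Delta$. Set
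\[
J(z)=\int_\R\Res_{s=s(y)}\dot o\ud y.
\]
For $z=\ii\zeta_n$ with $n$ large, $\dot o$ tends to $0$ as $\re s\to-\infty$. Shifting the contour in \eqref{eq:fgr}, we get $J(\ii\zeta_n)=0$.

We have
\[
e^{\ii\pi z^2/\Delta}J(z)=\int e^{zy+z^2\vartheta(y)/\Delta}\frac{P(y,z)}{(z+\kappa_1)^2(z+\kappa_2)^2}\ud y,
\]
where $P$ is a polynomial in $z$ whose coefficients grow at most exponentially in $y$. In the sector $|\arg(\zeta-M)|\leq\pi/4$, one has $\re\zeta^2\geq M^2+2M|\im\zeta|$. So for $z=\ii\zeta$ and $M$ large, this integral is holomorphic and polynomially bounded there. The map $\zeta\mapsto(\zeta-M)^2$ sends the sector onto a half-plane, where the zeros $(\zeta_n-M)^2\sim n\Delta$ violate the Blaschke condition. Therefore
\begin{equation}\label{eq:J}
J\equiv0.
\end{equation}

\smallskip
\emph{Step 2. Proof of $a=0$.} Here we choose $\sigma_-$. Set
\[
\ell(z)=\frac{(z-\kappa_2)(z+\kappa_1)}{\kappa_2-\kappa_1},
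\]
and let $z_*\in(-\kappa_2,-\kappa_1)$ solve $\ell(z_*)=2\kappa_1$.

The neutral density $o$ is a polynomial in $\alpha_2\beta_1$, $\alpha_1/\alpha_2$, $\beta_2/\beta_1$, $\alpha_3/\alpha_2$, divided by a power of $\tau_0$. Substitute $s=s'+y/(\kappa_2-\kappa_1)$. These four quantities become functions of $s'$ multiplied by $1$, $e^{2\kappa_1y}$, $e^{2\kappa_2y}$, $e^{-\ell(z)y}$, respectively. The pole in $s'$ converges as $y\to-\infty$. Computing the residue on a fixed circle, we find
\[
\Res_{s=s(y)}\dot o=e^{-\ell(z)y}\bigl(C_0(z)+C_1(z)e^{2\kappa_1y}+O(e^{\nu y})\bigr)\quad\text{as }y\to-\infty,
\]
with $\nu=\min(4\kappa_1,2\kappa_2)$, locally uniformly for $z\neq-\kappa_1,-\kappa_2$.

For $y\to+\infty$, we divide all the $\tau_n$ by $\alpha_1\alpha_2\beta_1\beta_2$ and substitute $s=s'-y/(\kappa_2-\kappa_1)$. The relevant quantities are now $(\alpha_1\beta_2)^{-1}$, $\alpha_1/\alpha_2$, $\beta_2/\beta_1$, $\alpha_3/\alpha_1$, of sizes $1$, $e^{-2\kappa_2y}$, $e^{-2\kappa_1y}$, $|e^{\ell(-z)y}|$. So the residue is $O(e^{\re\ell(-z)y})$.

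On $\ii\R\cup[z_*,0]$ we have $\re\ell(-z)<0$ and $\re\ell(z)<\nu$. Thus $J$ extends meromorphically to a neighborhood of this set, with a pole at $z_*$ unless $C_1(z_*)=0$. By \eqref{eq:J}, $C_1(z_*)=0$.

The coefficient $C_1$ comes from the part of $o$ which is bilinear in $(\alpha_1,\alpha_3)$ at $\beta_2=0$. There $\tau_{-1}=\beta_1$ and $\sigma_-=0$, so only $a\rho^m$ contributes. Moreover,
\[
\tau_0=1+\beta_1\sum_{j=1}^3\frac{\alpha_j}{(\kappa_j+\kappa_1)^2}.
\]
Denote the term $j=2$ by $e^{2X}$, and set $\kappa=\frac12(\kappa_1+\kappa_2)$, so that $\partial_y=\kappa\partial_X$. To the relevant order,
\[
\log\tau_0=\log(1+e^{2X})+\varphi_1+\varphi_3-\varphi_1\varphi_3,
\]
where $\varphi_j$ is a nonzero function of $s$ times $e^{\nu_jX}\sech X$, and $\nu_j=(\kappa_j+\kappa_1)/\kappa-1$. For $z=z_*$, we have $|\nu_1|<1$, $\nu_3<-1$ and $\nu_1^2+\nu_3^2=2$. Hence $\omega=\nu_1+\nu_3$ lies in $(-2,0)$. Also, $\varphi_1\varphi_3$ depends only on $X$.

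Let $\varrho=\sech^2X$ and $n=m-1$. Up to a nonzero factor, $C_1(z_*)$ equals $a\mathcal R$, where
\[
\mathcal R=\Res_{X=\ii\pi/2}\bigl[n\varrho^{n-1}\varphi_1''\varphi_3''-(\varrho^n)''\varphi_1\varphi_3\bigr],
\quad\varphi_j=e^{\nu_jX}\sech X.
\]
Since $\varphi_j''=(\nu_j^2+1-2\nu_j\tanh X-2\varrho)\varphi_j$,
\[
\varphi_1''\varphi_3''=e^{\omega X}\varrho\Bigl[\tfrac14\omega^2(\omega^2+4)-(2\omega^2+4)\varrho+4\varrho^2+(4\omega\varrho-\omega^3)\tanh X\Bigr].
\]
Let $R_j=\Res e^{\omega X}\varrho^j$. Then $R_1=-\omega e^{\ii\pi\omega/2}$. Using $(\varrho^j)''=4j^2\varrho^j-2j(2j+1)\varrho^{j+1}$ and integration by parts,
\[
\Res e^{\omega X}\varrho^j\tanh X=\frac\omega{2j}R_j,\quad R_{j+1}=\frac{4j^2-\omega^2}{2j(2j+1)}R_j.
\]
Consequently,
\begin{align*}
\mathcal R&=\frac{\omega^2}4\bigl((n-2)\omega^2+4n\bigr)R_n-\Bigl(\frac{2n^2\omega^2}{n+1}+4n(n+1)\Bigr)R_{n+1}+2n(2n+3)R_{n+2}\\
&=\frac{n(n-1)}{4(n+1)}\,\omega^2(\omega^2-4)R_n.
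\end{align*}
This is nonzero, because $n\geq2$ and $-2<\omega<0$. Thus $a=0$.

\smallskip
\emph{Step 3. High frequency asymptotics.} We now choose $\sigma_+$, so that $o=\sigma_+\Phi$ with $\Phi=b\rho^{m-1}+c\rho^3\sigma_-$. Let $y_*$ be the minimum point of the strictly convex function $p$. At the point $(y_*,s(y_*))$, we have $\tau_0=\partial_y\tau_0=0$, while $\partial_s\tau_0>0$ and $\partial_y^2\tau_0>0$. There, the equation for $r$ and the $s$-derivative of \eqref{eq:toda}, after clearing denominators, give
\[
\tau_{-1}(\partial_s\tau_0+\partial_y^2\tau_0)=0,\quad\partial_s\tau_0\,\partial_y^2\tau_0=\partial_s(\tau_1\tau_{-1}).
\]
Hence $\tau_{-1}=0$ and $\tau_1\neq0$ at this point.

We use coordinates $(x,s)$ centered at this point. The pair $(g,h)=(\tau_2/\tau_1,\tau_0/\tau_1)$ is a holomorphic solution of \eqref{eq:akns} near the origin, and
\[
\sigma_+=gh,\quad\rho=\partial_x^2\log h+\sigma_+,\quad\sigma_-=2\rho+\partial_x^2\log\rho-\sigma_+.
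\]
Give $x$ order $1$ and $s$ order $2$. Since $h_s-h_{xx}=2gh^2$ has order at least $4$,
\[
h=h_0(H_2+\mu_1H_3+\mu_2H_4)+\text{terms of order}\geq5,\quad h_0\neq0,
\]
where $H_2=x^2+2s$, $H_3=x^3+6xs$ and $H_4=x^4+12x^2s+12s^2$. The coefficient of $x^2$ in $\log(h(x,0)/x^2)$ is $\mu_2-\frac12\mu_1^2$. Since $\partial_x^2\log\tau_1=\sigma_+$ vanishes at the origin, \eqref{eq:p} yields
\begin{equation}\label{eq:mu}
\mu_2-\frac{\mu_1^2}2=\Bigl(\frac{p''''}{12p''}-\frac{(p''')^2}{18(p'')^2}\Bigr)(y_*)>0.
\end{equation}
The sign follows from the Cauchy-Schwarz inequality $(p''')^2\leq p''p''''$, valid for positive sums of exponentials.

Let $z=\ii\zeta$ with $\zeta\to+\infty$. The minimum of $\vartheta$ is nondegenerate, so the region $|x|\geq\zeta^{-1}\log\zeta$ contributes to $J$ a relative amount smaller than any power of $\zeta$. In the remaining region, we compute the residue on a circle of radius $\zeta^{-2}$. The estimates below hold there, up to powers of $\log\zeta$.

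By \eqref{eq:tau}, $\dot\tau_n=e^{zx-z^2s}z^{2n-2}(\tau_{n-1}+O(1/z))$, up to a common constant factor. Since $\tau_{-1}$ vanishes at the origin, $\dot h=e^{zx-z^2s}O(\zeta^{-3})$. Moreover, $\dot g=z^2e^{zx-z^2s}G$, where $G=1+G_1/z+\cdots$ is holomorphic in $(x,s,1/z)$. The linearized equation gives $\partial_xG_1=-2\sigma_+$, which vanishes at the origin. So $G=G(0,0)+O(\zeta^{-3})$. Finally, $\sigma_+=O(\zeta^{-2})$. It follows that, with a relative error $O(\zeta^{-3})$, we may replace $\dot o$ by
\[
z^2G(0,0)\,e^{zx-z^2s}\,h\,\Phi[h].
\]
Here $\Phi[h]$ denotes $\Phi$ computed with $\rho=\partial_x^2\log h$ and $\sigma_-=2\rho+\partial_x^2\log\rho$.

For a rational function $F$ with poles only on $H_2=0$, set
\[
\langle F\rangle=\frac{e^{1/2}}{\sqrt{2\pi}}\int_\R\Res_{s=-x^2/2}\bigl(Fe^{\ii x+s}\bigr)\ud x.
\]
For $h=H_2+\mu_1H_3+\mu_2H_4$, expand $\langle h\Phi[h]\rangle$ as a formal series $L_0+L_1\mu_1+L_2\mu_2+L_3\mu_1^2+\cdots$. After the scaling $(x,s)\mapsto(x/\zeta,s/\zeta^2)$, identity \eqref{eq:J} becomes
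\[
L_0+\zeta^{-1}L_1\mu_1+\zeta^{-2}(L_2\mu_2+L_3\mu_1^2)=o(\zeta^{-2}).
\]
In particular, $L_0=0$. Now consider
\[
h^v=e^{vx+v^2s}H_2(x+2vs,s)=H_2+vH_3+\tfrac12v^2H_4+\cdots.
\]
The function $h^v\Phi[h^v]e^{\ii x+s}$ is obtained from $H_2\Phi[H_2]e^{(\ii+v)x-(\ii+v)^2s}$ by the substitution $x\mapsto x+2vs$. At each order in $v$, this substitution only adds derivatives in $x$. By scaling, $\langle h^v\Phi[h^v]\rangle$ is thus a multiple of $L_0$, hence zero. This gives $L_3=-\frac12L_2$. By \eqref{eq:mu}, we conclude that
\begin{equation}\label{eq:L}
L_0=L_2=0.
\end{equation}

\smallskip
\emph{Step 4. Proof of $b=c=0$.} Let $K=\frac12H_2$ and $u=-x^2/K$. Then
\[
\langle u^jK^{-l}\rangle=\frac{e_{2j}}{(j+l-1)!}\quad(l\geq1),
\]
where $e_j$ is the value at $1$ of the $j$-th monic Hermite polynomial. Thus $e_0=e_1=1$, $e_{j+1}=e_j-je_{j-1}$, and
\[
(e_0,e_2,\dots,e_{12})=(1,0,-2,16,-132,1216,-12440).
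\]
Note that $H_4=12K^2(1-\frac16u^2)$. For $h=K+\mu K^2(1-\frac16u^2)$, to first order in $\mu$,
\begin{align*}
\rho&=\frac{1+u}K+\mu\bigl(1+2u+\tfrac32u^2+\tfrac13u^3\bigr),\\
h^3\rho^2\sigma_-&=\det(\partial_x^{i+j}h)_{0\leq i,j\leq2}=-1-\mu K(4+2u).
\end{align*}

Suppose first that $m=5$. To first order in $\mu$, we obtain
\begin{align*}
\langle h\rho^4\rangle&=\Bigl\langle\frac{(1+u)^4}{K^3}\Bigr\rangle+\mu\Bigl\langle\frac{(1+u)^3(5+9u+\frac{35}6u^2+\frac76u^3)}{K^2}\Bigr\rangle=\frac7{20}+\frac{163}{60}\mu,\\
\langle h\rho^3\sigma_-\rangle&=-\Bigl\langle\frac{1+u}{K^3}\Bigr\rangle-\mu\Bigl\langle\frac{3+6u+\frac{23}6u^2+\frac23u^3}{K^2}\Bigr\rangle=-\frac12-\frac{13}6\mu.
\end{align*}
So \eqref{eq:L} reads $7b=10c$ and $163b=130c$, which gives $b=c=0$.

Suppose now that $c=0$ and $n=m-1\geq3$. Then $L_0$ is a nonzero multiple of $bN$, where
\[
N=\sum_{j=0}^n\binom nj\frac{(2n-2)!}{(n+j-2)!}\,e_{2j}.
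\]
We reduce the integer $N$ modulo the odd number $M=2n-3\geq3$. From
\[
e_M=1+M\sum_{i\geq1}(-1)^i\frac{(2i-1)!}{2^i\,i!}\binom{M-1}{2i-1}
\]
we get $e_M\equiv1$. The recurrence then gives $e_{M+1}\equiv1$ and $e_{M+3}\equiv-2$. The terms of $N$ with $j\leq n-2$ are multiples of $M$. Hence
\[
2N\equiv2e_{2n}+2n(2n-2)e_{2n-2}\equiv2n-4\equiv-1\pmod M.
\]
Thus $N\neq0$ and $b=0$.
\end{proof}

\end{document}
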